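\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tef}{transcendental entire function}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Singleton components of $K(f)$ for $f$ entire]{Singleton components of the set where \\ the iterates of an entire function are bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K(f)$ be the set of points with bounded orbit under a \tef\ $f$, and let $J(f)$ be the Julia set. With no assumption on $f$, we show that either one component of $K(f)$ contains $K(f)\cap J(f)$, or the singleton components of $K(f)$ form a set of positive Hausdorff dimension near every point of $J(f)$. In the first case $K(f)$ is connected, except possibly when $f$ has an unbounded Siegel disc containing no curve to infinity. The proof rests on a form of the Branner--Hubbard theorem that holds for every non-linear entire function.
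\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an entire function, with iterates $f^n$, Fatou set $F(f)$ and Julia set $J(f)$. We study the components of
\[ K(f)=\{z\in\C : (f^n(z))_{n\in\N}\text{ is bounded}\}. \]

For a non-linear polynomial these are well understood. If $K(f)$ is disconnected then it has uncountably many components, and a component is a point unless its orbit includes a periodic component containing a critical point. The latter statement settles a conjecture of Branner and Hubbard. It is due to Qiu and Yin \cite{QY}; see also Kozlovski and van Strien \cite{KvS}.

For transcendental $f$, Osborne \cite[Theorems 1.1 and 1.3(a)]{Os} showed that a disconnected $K(f)$ has infinitely many components, and that a disconnected $K(f)\cap J(f)$ has uncountably many. He recovered both polynomial results when $f$ is \emph{strongly polynomial-like}, which means that $f$ has polynomial-like restrictions whose domains exhaust the plane \cite[Theorems 1.3(b) and 1.4]{Os}. The complement of $K(f)$ is known to be either connected or to have uncountably many components, for every transcendental $f$ \cite[Theorem 4.6]{ORS}. We know of no such result in the literature for $K(f)$ itself.

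Two difficulties arise for general $f$. There need be no proper restriction to which polynomial theory applies, and $K(f)$ might be disconnected merely because some Fatou component has no bounded orbit on its boundary. We overcome the first difficulty, and confine the second to the following situation.

\begin{definition}
A Siegel disc $V$ of $f$ is \emph{wild} if no curve in $V$ tends to $\infty$ or to a point of $K(f)\cap\partial V$.
\end{definition}

A wild Siegel disc is unbounded, since the boundary of a bounded Siegel disc lies in $K(f)$. We say that a set $S$ has \emph{many singleton components} if, in every neighbourhood of every point of $J(f)$, the points $z$ for which $\{z\}$ is a component of $S$ form a set of positive Hausdorff dimension.

\begin{theorem}\label{main}
Let $f$ be a \tef.
\begin{enumerate}[(a)]
\item Either $K(f)\cap J(f)$ is connected, or it has many singleton components.
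\item Either one component of $K(f)$ contains $K(f)\cap J(f)$, or $K(f)$ has many singleton components.
\item In the first case of (b), any other component of $K(f)$ is an unbounded Fatou component that is eventually mapped into a wild Siegel disc.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{dich}
Let $f$ be a \tef.
\begin{enumerate}[(a)]
\item $K(f)$ has uncountably many components if and only if it has a singleton component.
\item If $f$ has no wild Siegel disc, then $K(f)$ is either connected or has many singleton components.
\end{enumerate}
\end{corollary}

\begin{remarks*}
\begin{enumerate}[1.]
\item The Siegel discs of a strongly polynomial-like function are bounded \cite[Theorem 1.4(b)]{Os}. So these results contain both parts of \cite[Theorem 1.3]{Os}, with a stronger conclusion.
\item There is no positive lower bound for the dimension that is independent of $f$, since $K(f)$ can have arbitrarily small Hausdorff dimension \cite{Be12}.
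\item We have not been able to decide whether the extra components allowed by Theorem~\ref{main}(c) can occur. By Theorem~\ref{main}, this is the only way in which a disconnected $K(f)$ could have countably many components.
\end{enumerate}
\end{remarks*}

The singletons come from a theorem of Branner--Hubbard type. Suppose that a forward invariant set is partitioned into finitely many relatively closed sets $A_1,\dots,A_m$. The \emph{itinerary} of one of its components $K$ is the sequence $(\sigma_j)$ defined by $f^j(K)\subset A_{\sigma_j}$.

\begin{theorem}\label{itin}
Let $f$ be a \tef, and let $K$ be a component of $K(f)$ that is not a singleton. Then the itinerary of $K$ is eventually periodic, for every partition of $K(f)$ into finitely many relatively closed sets.
\end{theorem}

We do not assert that $K$ itself is eventually periodic: the period and preperiod may depend on the partition.

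Theorem~\ref{itin} follows from a local result. Let $N$ be a finite union of bounded Jordan domains with disjoint closures. A \emph{piece of depth $n$} is a component of
\[ \{z : f^j(z)\in N\text{ for }0\le j\le n\}. \]
No relation between $N$ and $f(N)$ is assumed, so the maps between pieces need not be proper.

\begin{theorem}\label{local}
Let $f$ be a non-linear entire function. Let $C$ be a non-degenerate continuum that meets $J(f)$, and suppose that the sets $f^j(C)$, $j\ge0$, all lie in one compact subset of $N$. Then, for arbitrarily large $n$, there are integers $j_0\ge0$ and $q\ge1$, and pieces $Q'\subset Q$ of depths $n+q$ and $n$, such that for $j\ge j_0$
\[ f^j(C)\subset Q'\ \text{ if } q\mid j-j_0,\qquad f^j(C)\cap Q=\emptyset\ \text{ otherwise}. \]
\end{theorem}

For polynomial-like maps this gives back the theorem of Qiu and Yin, on which \cite[Theorem 1.4(a)]{Os} is based; see the end of Section~\ref{sec2}. The area, rather than the combinatorics, of wandering continua has recently been studied by Lim \cite{Lim}.

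We prove Theorem~\ref{local} in Section~\ref{sec2} and deduce Theorem~\ref{itin} in Section~\ref{sec3}. Section~\ref{sec4} deals with Fatou components that have no bounded orbit on the boundary, and Section~\ref{sec5} completes the proofs of Theorem~\ref{main} and Corollary~\ref{dich}.

\medskip
\textbf{Background and terminology}

Our general reference is \cite{Be93}. Let $f$ be transcendental entire. The set $J(f)$ is perfect and periodic points are dense in it, so $K(f)\cap J(f)$ is dense in $J(f)$. The \emph{blowing up property} says that, if an open set $G$ meets $J(f)$ and a compact set $H$ omits the exceptional point of $f$ (if there is one), then $f^n(G)\supset H$ for all large $n$.

A Fatou component that meets $K(f)$ is contained in $K(f)$, and it is simply connected \cite[Theorem 3.1]{Ba}. We use the following recent theorem of Prochorov, Rempe and Waterman \cite[Theorem 1.2]{PRW}; see also the independent work of Drach, Pardo-Sim\'on and U\v{c}akar \cite{DPU}.

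\begin{theorem}\label{prw}
A \tef\ has no wandering Fatou component in $K(f)$.
\end{theorem}

Thus each Fatou component in $K(f)$ is eventually mapped into an immediate attracting basin, an immediate parabolic basin or a Siegel disc.

\section{Proof of Theorem \ref{local}}\label{sec2}

As in \cite{KvS,QY}, we combine the Covering Lemma of Kahn and Lyubich with a long chain of nested annuli. Since our maps are not proper, we work with Dirichlet integrals and pay for the lack of properness by means of cut-off functions. A similar principle is used for hyperbolic area in \cite{PRW}. The cost depends on how much the pieces along an orbit overlap, so we replace the nest used in \cite{KvS,QY} by one in which overlaps are controlled.

\subsection*{Two known results}
A \emph{disc} is a Riemann surface conformally equivalent to the unit disc $\D$. A \emph{test function} on a disc $V$ is a locally Lipschitz function $u:V\to[0,1]$ with compact support. We write $\E(u)=\int|\nabla u|^2$. For a continuum $B\subset V$, let $\capa(B,V)$ be the infimum of $\E(u)$ over test functions equal to $1$ on $B$. This is the reciprocal of the modulus of the annulus between $B$ and $\partial V$.

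\begin{lemma}[Covering Lemma \cite{KL}]\label{kl}
Let $\eta\in(0,1]$, and let $\Phi:U\to V$ be a proper holomorphic map of degree at most $D$ between discs. Let $B\subset B'\subset V$, where $B$ is a continuum and $B'$ is a simply connected domain. Suppose that $\Phi$ has degree at most $d$ on each component of $\Phi^{-1}(B')$. Then each component $A$ of $\Phi^{-1}(B)$ satisfies
\[ \capa(A,U)\le\max\{M(\eta,D),\ \eta\capa(B,B'),\ 2d^2\eta^{-1}\capa(B,V)\}, \]
where $M(\eta,D)$ depends only on $\eta$ and $D$.
\end{lemma}

In \cite{KL} this is stated for Jordan discs, in terms of moduli. The form above follows by filling in $B$ and approximating it from outside, and $B'$ from inside, by Jordan discs.

\begin{lemma}[{\cite[Theorem 3.1]{Ri}}]\label{rich}
If $f$ is analytic on the closure of a bounded Jordan domain, then $f=p\circ\phi$ in that domain, for some polynomial $p$ and some injective analytic map $\phi$.
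\end{lemma}

\subsection*{Pieces and cut-offs}
Let $f$, $N$ and $C$ be as in Theorem~\ref{local}. Put $C_j=f^j(C)$ and $X=\overline{\bigcup_j C_j}$. A piece is always understood to carry its depth.

Pieces are simply connected, by the maximum principle. If two pieces meet, then the deeper lies in the other. Only finitely many pieces of each depth meet the compact set $X$. For $0\le i\le n$, let $P(i,n)$ be the piece of depth $n-i$ containing $C_i$. Then
\[ f^{j-i}(P(i,n))\subset P(j,n),\quad\text{for } i\le j\le n. \]
A \emph{visit} to a piece $Q$ is a time $j$ such that $C_j\subset Q$.

For $i\le a\le n$, we measure overlaps by
\[ \mu(i,a;n)=\max_{z\in\C}\#\{j\in[i,a] : z\in P(j,n)\}. \]
Clearly $\mu(i,a;n)\le\mu(i,b;n)+\mu(b,a;n)$ for $i\le b\le a$.

\begin{lemma}\label{mult}
There are at least $\mu(i,a;n)$ visits to $P(a,n)$ in $[i,a]$.
\end{lemma}

\begin{proof}
Suppose that $P(j_1,n),\dots,P(j_r,n)$ have a common point, where $i\le j_1<\dots<j_r\le a$. Then $C_{j_1}\subset P(j_1,n)\subset P(j_l,n)$ for each $l$. Applying $f^{a-j_l}$ shows that $j_1+a-j_l$ is a visit to $P(a,n)$.
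\end{proof}

Apply Lemma~\ref{rich} in a round disc containing $N$. Let $\Sigma$ be the set of finite critical values of $p$, and put $\lambda=(\deg p)^{\#\Sigma}$.

\begin{lemma}\label{ext}
Let $i\le a\le n$. Then $P(i,n)$ embeds conformally in a disc $U$ in such a way that $f^{a-i}$ extends to a proper holomorphic map $\Phi:U\to P(a,n)$ with the following property. If $B'\subset P(a,n)$ is a simply connected domain and
\begin{equation}\label{count}
\#\{j\in[i,a] : v\in P(j,n),\ f^{a-j}(v)\in B'\}\le r\quad\text{for all }v\in\C,
\end{equation}
then $\Phi$ has degree at most $\lambda^r$ on each component of $\Phi^{-1}(B')$. In particular, $\deg\Phi\le\lambda^{\mu(i,a;n)}$.
\end{lemma}

\begin{proof}
Put $U_a=P(a,n)$, and suppose that a disc $U_j\supset P(j,n)$ has been constructed, where $j>i$. Let $P'$ be the component of $p^{-1}(P(j,n))$ containing $\phi(P(j-1,n))$. Then $p:P'\to P(j,n)$ is a branched covering between discs, unbranched outside $\Sigma_j=\Sigma\cap P(j,n)$.

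The inclusion of $P(j,n)\setminus\Sigma_j$ in $U_j\setminus\Sigma_j$ induces an isomorphism of fundamental groups. So this covering extends to a holomorphic branched covering $\Phi_j:U_{j-1}\to U_j$ with the same degree and the same critical points. By the Riemann--Hurwitz formula, $U_{j-1}$ is a disc. We embed $P(j-1,n)$ in it by $\phi$, so that $\Phi_j$ extends $f$.

Take $U=U_i$ and $\Phi=\Phi_a\circ\dots\circ\Phi_{i+1}$. Let $B'_j\subset U_j$ be successive pullbacks of $B'=B'_a$. They are simply connected, so $\Phi_j:B'_{j-1}\to B'_j$ is univalent unless $B'_j$ contains some $v\in\Sigma_j$. In that case $v\in P(j,n)$ and $f^{a-j}(v)\in B'$. This happens for at most $r\,\#\Sigma$ values of $j$, and each contributes a factor of at most $\deg p$.
\end{proof}

On each component of $N$, let $\rho$ be the modulus of a Riemann map onto $\D$. Fix $t_0\in(0,1)$ such that $\rho\le t_0$ on $X$. For $t_0\le t<1$, let $I_t(i,n)$ be the component containing $C_i$ of the compact set
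\[ \{z : f^{j-i}(z)\in N\text{ and }\rho(f^{j-i}(z))\le t,\text{ for } i\le j\le n\}. \]
This is a continuum in $P(i,n)$, and $f^{j-i}$ maps it into $I_t(j,n)$.

Given $t_0\le t<t'<1$, put $\delta=t'-t$. Let $\chi:N\to[0,1]$ equal $1$ where $\rho\le t$, equal $0$ where $\rho\ge t'$, and be affine in $\rho$ in between. Then $\E(\chi)\le c_0\delta^{-2}$, where $c_0$ depends only on $N$. The \emph{cut-off for $[i,a]$} on $P(i,n)$ is the function
\[ \kappa=\min_{i\le j\le a}\chi\circ f^{j-i}. \]
It equals $1$ on $I_t(i,n)$.

\begin{lemma}\label{cut}
Let $\kappa$ be as above, and put $\mu=\mu(i,a;n)$.
\begin{enumerate}[(a)]
\item If $\psi$ is a test function on $P(a,n)$, then $\E(\psi\circ f^{a-i})\le\lambda^\mu\E(\psi)$, where the first integral is over $P(i,n)$.
\item $\E(\kappa)\le c_0\mu\lambda^\mu\delta^{-2}$.
\item Let $u:P(i,n)\to[0,1]$ be locally Lipschitz and vanish outside the preimage under $f^{a-i}$ of a compact set $L\subset P(a,n)$. Then $\min\{u,\kappa\}$ is a test function on $P(i,n)$, with Dirichlet integral at most $\E(u)+\E(\kappa)$. If $a=n$, then $\kappa$ is itself a test function.
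\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{ext}, the maps $f^{j-i}$, $i\le j\le a$, are at most $\lambda^\mu$-to-one on $P(i,n)$. This gives (a), and also
\[ \E(\kappa)\le\lambda^\mu\sum_{j=i}^a\int_{P(j,n)}|\nabla\chi|^2\le\mu\lambda^\mu\E(\chi). \]
For (c), let $z$ be a limit of points at which $\min\{u,\kappa\}>0$. Then $f^{j-i}(z)\in\{\rho\le t'\}$ for $i\le j\le a$, and $f^{a-i}(z)\in L$. So $z$ lies in a piece of depth $n-i$, which must be $P(i,n)$. Hence the support is compact. The same argument applies to $\kappa$ when $a=n$.
\end{proof}

Choose $x\in C\cap J(f)$. By Montel's theorem, $r_n=\operatorname{dist}(x,\partial P(0,n))$ tends to $0$. As $P(0,n)$ is simply connected, every circle about $x$ with radius between $r_n$ and $\frac12\operatorname{diam}C$ meets both $C$ and $\C\setminus P(0,n)$. The Cauchy--Schwarz inequality on these circles gives
\begin{equation}\label{infty}
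\capa(C,P(0,n))\ge\frac1{2\pi}\log\frac{\operatorname{diam}C}{2r_n}\to\infty\quad\text{as }n\to\infty.
\end{equation}

\subsection*{The nest}
Call a piece $Q$ \emph{recurrent} if it has infinitely many visits $b_1<b_2<\cdots$. If $Q$ has depth $m$, its \emph{return pieces} are $T_r=P(b_r,b_{r+1}+m)$. Every point of $T_r$ first returns to $Q$ after exactly $b_{r+1}-b_r$ steps. Hence distinct return pieces are disjoint.

\begin{lemma}\label{gaps}
For each recurrent piece, the gaps $b_{r+1}-b_r$ are bounded.
\end{lemma}

\begin{proof}
Otherwise there are arbitrarily large $r$ for which $b_{r+1}-b_r$ exceeds all earlier gaps. For such $r$, the first visit to $T_r$ is $b_r$. Put $n=b_{r+1}+m$. By Lemma~\ref{mult},
\[ \mu(0,n;n)\le\mu(0,b_r;n)+\mu(b_r,b_{r+1};n)+\mu(b_{r+1},n;n)\le 1+2+(m+1). \]
So the cut-offs for $[0,n]$ have bounded Dirichlet integrals, contrary to \eqref{infty}.
\end{proof}

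If the sequence $(T_r)$ is eventually constant, then $Q$ and its final return piece $Q'$ are as in Theorem~\ref{local}. We therefore assume, for a contradiction, that there exists $n_0$ such that \emph{this happens for no recurrent piece of depth at least $n_0$}. Put $R=n_0+3$.

\begin{lemma}\label{nest}
There are recurrent pieces $Q_k$, $k\ge0$, of depths $n_0<n_1<\cdots$, with the following properties.
\begin{enumerate}[(i)]
\item If $b$ is a visit to $Q_{k+1}$, then $b$ and $b+n_{k+1}-n_k$ are visits to $Q_k$, and there is exactly one visit to $Q_k$ strictly between them.
\item For every $z\in\C$, a closed interval of length $n_k$ contains at most $R$ times $\tau$ such that $f^\tau(z)\in Q_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_0$ be any recurrent piece of depth $n_0$; then (ii) is trivial. Suppose that $Q_k$ has been chosen, with visits $b_r$ and return pieces $T_r$. There are infinitely many $r$ with $T_r\ne T_{r+1}$. By Lemma~\ref{gaps}, infinitely many of these give the same piece $P(b_r,b_{r+2}+n_k)$, which we take as $Q_{k+1}$.

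Each point of $Q_{k+1}$ lies in $T_r$. Its first return to $Q_k$ lands in $T_{r+1}$, and so outside $Q_{k+1}$. Its second return occurs at time $n_{k+1}-n_k$. This gives (i).

Now suppose that an orbit lies in $Q_{k+1}$ at times $\tau_0<\dots<\tau_l\le\tau_0+n_{k+1}$, where $l\ge1$. Then $\tau_1\ge\tau_0+n_{k+1}-n_k$, so $\tau_l-\tau_1\le n_k$. The orbit lies in $Q_k$ at least $2l-1$ times during $[\tau_1,\tau_l]$. Thus $2l-1\le R$, and so $l+1\le R$ because $R\ge3$.
\end{proof}

If $b$ is a visit to $Q_k$, we call $[b,b+n_k]$ an \emph{occurrence} of $Q_k$, and we let $b^*$ be the first visit to $Q_k$ later than $b+n_k$. The level $k$ to which $*$ refers will be clear. By (ii), there are at most $R+1$ visits to $Q_k$ in $[b,b^*]$. Define
\[ W_k(t)=\sup_b\ \capa\bigl(I_t(b,b^*+n_k),\,Q_k\bigr), \]
where $b$ runs over the visits to $Q_k$. This is non-decreasing in $t$. Using the cut-off for $[b,b+n_k]$ as a test function gives
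\begin{equation}\label{crude}
W_k(t)\le c_0(n_k+1)\lambda^{n_k+1}(t'-t)^{-2},\quad\text{for }t_0\le t<t'<1.
\end{equation}

\subsection*{The main estimate}

\begin{lemma}\label{key}
There is a constant $c$ such that, for $k\ge1$ and $t_0\le t<t'<1$,
\[ W_k(t)\le\tfrac18\max_{l<k}W_l(t')+c\,(t'-t)^{-2}. \]
\end{lemma}

\begin{proof}
Put
\[ s=2R,\qquad d=\lambda^{7R},\qquad \eta=\frac1{8d},\qquad Z=256d^4. \]
By \eqref{crude} we may assume that $k\ge Zs$. Let $\delta=t'-t$ and $W=1+\max_{l<k}W_l(t')$. Below, $c$ denotes constants independent of $k$, $t$, $t'$ and the visit considered.

Fix a visit $i$ to $Q_k$, and put $n=i+n_k$ and $n'=i^*+n_k$. We must estimate $\capa(I_t(i,n'),P(i,n))$.

\emph{Step 1: choice of times.}
By Lemma~\ref{nest}(i), $P(n-n_l,n)=Q_l$ for all $l\le k$. Together with Lemma~\ref{mult}, the same property gives
\begin{equation}\label{m1}
\mu(i,n-n_l;n)\le3(k-l),\quad\text{for }l<k.
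\end{equation}
Put $a=n-n_{k-Zs}$ and $V=P(a,n)$. We use the $Z$ levels
\[ \mathcal L=\{k-s,\,k-2s,\,\dots,\,k-Zs\}. \]
Let $e_l$ be the first visit to $Q_l$ later than $n$, so that $e_k=i^*$. For $l\in\mathcal L$, put
\[ b_l=e_l^*,\qquad m_l=b_l+n_l,\qquad m_l'=b_l^*+n_l. \]
Then $b_l^*$ is among the first $2R+1$ visits to $Q_l$ after $n$.

By Lemma~\ref{nest}(i), an interval containing $r\ge1$ occurrences of $Q_{l+1}$ contains at least $r+1$ occurrences of $Q_l$. So each occurrence of $Q_{l+s}$ contains at least $2R+1$ occurrences of $Q_l$, and hence $m_l'\le e_{l+s}+n_{l+s}$. It follows that
\begin{equation}\label{order}
m_l'\le n'\ \text{ for } l\in\mathcal L,\qquad m_l'<b_{l'}\ \text{ for } l<l'\text{ in }\mathcal L.
\end{equation}
For $l\in\mathcal L$ we have $n-a\le n_l$. So there are at most $R$ visits to $Q_l$ in $[a,n]$, and there are at most $R+1$ in $(n,b_l]$. By Lemma~\ref{mult},
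\begin{equation}\label{m2}
\mu(a,b_l;m_l)\le2R+1.
\end{equation}

\emph{Step 2: capacities at time $a$.}
Put $B=I_t(a,n')$ and $B'=P(a,m_{k-s})$. For $l\in\mathcal L$, choose a test function $\psi_l$ on $Q_l$ that equals $1$ on $I_{t'}(b_l,m_l')$ and has $\E(\psi_l)\le W$. On $P(a,m_l)$, let $u_l=\psi_l\circ f^{b_l-a}$, and let $\kappa_l$ be the cut-off for $[a,b_l]$. By \eqref{m2} and Lemma~\ref{cut},
\[ \E(u_l)\le dW,\qquad \E(\kappa_l)\le c\delta^{-2}. \]
Let $G_l$ be the component of $\{\min\{u_l,\kappa_l\}>0\}$ containing $C_a$. Let $w_l$ equal $\min\{u_l,\kappa_l\}$ on $G_l$ and $0$ elsewhere. This is a test function on $P(a,m_l)\subset V$, and it equals $1$ on $B$ by \eqref{order}. Taking $l=k-s$, we obtain
\begin{equation}\label{collar}
\capa(B,B')\le dW+c\delta^{-2}.
\end{equation}

Let $l<l'$ be in $\mathcal L$. The set $G_{l'}$ is connected, contains $C_a$, and satisfies $\rho\circ f^{j-a}<t'$ for $a\le j\le b_{l'}$. By \eqref{order} it lies in $I_{t'}(a,m_l')$, where $u_l=1$. Therefore, at almost every point, at most one of the functions $|\nabla u_l|\mathbf 1_{G_l}$ is non-zero. Since $|\nabla w_l|\le(|\nabla u_l|+|\nabla\kappa_l|)\mathbf 1_{G_l}$ almost everywhere, the average $w=Z^{-1}\sum_{l\in\mathcal L}w_l$ satisfies
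\[ \E(w)^{1/2}\le(dW/Z)^{1/2}+c\delta^{-1}. \]
Hence
\begin{equation}\label{big}
\capa(B,V)\le2dW/Z+c\delta^{-2}.
\end{equation}

\emph{Step 3: pulling back to time $i$.}
Let $\Phi:U\to V$ be the extension of $f^{a-i}:P(i,n)\to V$ given by Lemma~\ref{ext}. By \eqref{m1}, $\deg\Phi\le\lambda^{3Zs}$.

We check that $B'$ satisfies \eqref{count} with $r=7R$. Write $l=k-s$ and fix $v$. By \eqref{m1}, at most $3s=6R$ of the times $j$ counted in \eqref{count} satisfy $j\le n-n_l$. The others lie in an interval of length $n_l$, and for each of them $f^{b_l-j}(v)\in f^{b_l-a}(B')\subset Q_l$. By Lemma~\ref{nest}(ii) there are at most $R$ of these. Thus $\Phi$ has degree at most $d$ on each component of $\Phi^{-1}(B')$.

Let $A$ be the component of $\Phi^{-1}(B)$ containing $I_t(i,n')$. Since $\eta d=4d^3/(\eta Z)=\frac18$, Lemma~\ref{kl}, \eqref{collar} and \eqref{big} give
\[ \capa(A,U)\le W/8+c\delta^{-2}. \]
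Take a test function on $U$ equal to $1$ on $A$, restrict it to $P(i,n)$, and form its minimum with the cut-off for $[i,a]$. By Lemma~\ref{cut} and \eqref{m1}, this shows that
\[ \capa(I_t(i,n'),P(i,n))\le\capa(A,U)+c\delta^{-2}. \]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $t_\infty\in(t_0,1)$ and put $t_r=t_\infty-2^{-r}(t_\infty-t_0)$. Let $S_k=\max_{l\le k}W_l$. By Lemma~\ref{key} and \eqref{crude},
\[ S_k(t_r)\le\tfrac18S_k(t_{r+1})+c'4^r, \]
with $c'$ independent of $k$ and $r$. Iterating gives $S_k(t_0)\le8^{-r}S_k(t_\infty)+2c'$. As $S_k(t_\infty)$ is finite, we conclude that $W_k(t_0)\le2c'$ for all $k$.

Now let $b$ be the first visit to $Q_k$. Then $\capa(C_b,Q_k)\le2c'$, and $\mu(0,b;b+n_k)=1$ by Lemma~\ref{mult}. So Lemma~\ref{cut} bounds $\capa(C,P(0,b+n_k))$ independently of $k$. This contradicts \eqref{infty}.
\end{proof}

\begin{remark*}
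Suppose that $f:N\to f(N)$ is polynomial-like, and that $C$ is a non-degenerate component of its filled Julia set. Take $n$ in Theorem~\ref{local} so large that any critical point lying in a recurrent piece of depth $n$ lies in recurrent pieces of all depths. Then $f^q:Q'\to Q$ is proper, $\overline{Q'}\subset Q$, and the critical values of this map lie in recurrent pieces of all depths. Their orbits under $f^q$ therefore stay in $Q'$. So the set of points that never leave $Q'$ under $f^q$ is connected. It contains $C_{j_0}$, so the degree is at least $2$. Hence the orbit of $C$ includes a periodic component containing a critical point, as in \cite{QY}.
\end{remark*}

\section{Proof of Theorem \ref{itin}}\label{sec3}

From now on $f$ is transcendental. We use the fact that a countable union of compact, totally disconnected plane sets is totally disconnected; see \cite[Lemma 2.5]{Os}. Theorem~\ref{itin} is the case $S=K(f)$ of the following lemma.

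\begin{lemma}\label{gen}
Let $S$ be a forward invariant, relatively closed subset of $K(f)$ that contains every Fatou component that it meets. Let $S$ be partitioned into relatively closed sets $A_1,\dots,A_m$. Then every component $K$ of $S$ that is not a singleton has an eventually periodic itinerary.
\end{lemma}

\begin{proof}
If $K$ meets $F(f)$, then it contains a Fatou component and we apply Theorem~\ref{prw}. So suppose that $K\subset J(f)$. The sets
\[ \{z\in K : |f^n(z)|\le r\text{ for all }n\ge0\},\quad r\in\N, \]
are compact and their union is $K$. Hence one of them contains a non-degenerate continuum $C$.

The closure $X$ of $\bigcup_j f^j(C)$ is a compact, forward invariant subset of $S\cap J(f)$. It is the disjoint union of the compact sets $X_i=X\cap A_i$. By the maximum principle and Montel's theorem, the bounded complementary components of $X_i$ lie in $F(f)$, so they do not meet $X$. The compact sets obtained by filling in the $X_i$ are therefore pairwise disjoint.

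Each of these filled sets has connected complement. So it has arbitrarily small neighbourhoods that are finite unions of Jordan domains with disjoint closures. We can thus choose $N\supset X$ so that no component of $N$ meets two of the $X_i$.

Apply Theorem~\ref{local}. For $0\le r<q$, the set $f^r(Q')$ lies in a single component of $N$. So the itinerary of $C$, which is that of $K$, has period $q$ from time $j_0$ onwards.
\end{proof}

\section{Isolated Fatou components}\label{sec4}

We call a Fatou component $U\subset K(f)$ \emph{isolated} if $\partial U\cap K(f)=\emptyset$. A curve $\gamma:[0,\infty)\to V$ in a Fatou component $V$ is \emph{good} if it tends to $\infty$ or to a point of $K(f)\cap\partial V$. Thus a Siegel disc is wild exactly when it contains no good curve.

Suppose that an iterate $G$ of $f$ maps $U$ into $V$, where $U,V\subset K(f)$ are Fatou components with Riemann maps $\phi_U,\phi_V$ from $\D$. Then $\phi_V^{-1}\circ G\circ\phi_U$ is an inner function, because almost all radial limits of $\phi_U$ are points of $J(f)$.

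If $V$ is an immediate attracting or parabolic basin of period $p$, then $f^p$ is not an automorphism of $V$. In the attracting case this follows from the Schwarz lemma. In the parabolic case the Fatou coordinate would otherwise map $V$ conformally onto $\C$.

The next proof uses the familiar device of pulling back an arc and estimating length by area; compare \cite{PZ}.

\begin{lemma}\label{good}
Every immediate attracting or parabolic basin $V$ contains a good curve.
\end{lemma}

\begin{proof}
Let $p$ be the period of $V$, and put $g=f^p$ and $h=\phi_V^{-1}\circ g\circ\phi_V$. We may assume that no curve in $V$ tends to $\infty$. Then every path in $V$ that avoids the critical values of $g$ can be lifted by $g$, from any preimage in $V$ of its initial point.

As $h$ is inner and not an automorphism, $h'$ is non-constant. Consider the paths
\[ \alpha_t(x)=\phi_V\bigl((1-x)h(t)+xt\bigr),\quad 0\le x\le1, \]
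where $t$ lies in a small closed disc $B\subset\D$ about a point at which $h'$ is not real. Then $g(\alpha_t(1))=\alpha_t(0)$. If $B$ is small enough, then $t\mapsto\alpha_t(x)$ is injective on $B$ for each $x$, and $|\partial_x\alpha|\le M|\partial_t\alpha|$ for some constant $M$.

A given point lies on $\alpha_t$ only for $t$ in a set of zero area. So, replacing $B$ by a smaller disc, we may assume that the compact set $E=\bigcup_{t\in B}\alpha_t([0,1])$ omits the fixed point to which $g^n$ converges in $V$. There is then $n_1$ such that $g^n(E)\cap E=\emptyset$ for $n\ge n_1$. Consequently no point lies in more than $n_1$ of the sets $g^{-n}(E)$.

For $t$ in a set $T$ of full measure in $B$, the path $\alpha_t$ avoids the critical values of all iterates of $g$. By repeated lifting, it extends to a curve $\gamma_t:[0,\infty)\to V$ with $g(\gamma_t(x+1))=\gamma_t(x)$.

Fix $n\ge0$ and $x\in(0,1)$. Locally, $\gamma_t(n+x)$ is obtained by applying a branch of $g^{-n}$ to $\alpha_t(x)$. So $t\mapsto\gamma_t(n+x)$ is injective on $T$ and locally the restriction of a holomorphic map, and the bound $|\partial_x\gamma|\le M|\partial_t\gamma|$ persists. In the spherical metric, therefore,
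\[ \int_T\|\gamma_t'(n+x)\|^2\,dA(t)\le M^2\operatorname{area}(g^{-n}(E)). \]
Summing over $n$ and integrating over $x$, we find $t\in T$ such that $\gamma=\gamma_t$ satisfies $\int_0^\infty\|\gamma'\|^2<\infty$.

The spherical distance from $\gamma(x+1)$ to its image $\gamma(x)$ thus tends to $0$. So every finite accumulation point of $\gamma$ is fixed by $g$. The accumulation set in the sphere is connected and countable, so $\gamma$ converges, and the limit is a fixed point of $g$.

If this limit were in $V$, it would be the attracting fixed point, which has a forward invariant neighbourhood disjoint from $E$. This is impossible, because $g^n(\gamma(n))\in E$ for all $n$. Hence $\gamma$ is good.
\end{proof}

We need three classical facts about boundary behaviour.
\begin{itemize}
\item If a curve in a simply connected domain tends to a boundary point, possibly $\infty$, then its preimage under a Riemann map ends at a point of $\partial\D$, where the Riemann map has that boundary point as radial limit \cite[Chapter 2]{Po}.
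\item (Koebe's lemma.) A non-constant bounded analytic function in $\D$ cannot tend uniformly to a constant on a sequence of curves that approach $\partial\D$ and have diameters bounded below.
\item If an inner function does not extend analytically across $\xi\in\partial\D$, then in every neighbourhood of $\xi$ it takes all values in $\D$ outside a set of logarithmic capacity zero \cite[Theorem II.6.6]{Ga}.
\end{itemize}

\begin{lemma}\label{sep}
Let $U$ be an isolated Fatou component that is not eventually mapped into a wild Siegel disc. Then $U$ contains a set $\Gamma$, closed in $\C$, such that two components of $\C\setminus\Gamma$ meet $J(f)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{prw} and Lemma~\ref{good}, some iterate $G$ of $f$ maps $U$ into a periodic component $V$ that contains a good curve. Let $p$ be the period of $V$, and put $h=\phi_V^{-1}\circ G\circ\phi_U$. If $V$ is a basin, we may assume that $h$ is not an automorphism, by replacing $G$ with $f^p\circ G$ if necessary.

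For a good curve $\gamma$ in $V$, the curve $\tilde\gamma=\phi_V^{-1}\circ\gamma$ ends at some $\zeta\in\partial\D$. Call $\xi\in\partial\D$ \emph{marked} if, for some good curve $\gamma$, there are $z_n\to\xi$ in $\D$ and $x_n\to\infty$ with $h(z_n)=\tilde\gamma(x_n)$.

We first show that there are at least two marked points. Suppose that $h$ is an automorphism, so that $V$ is a Siegel disc. If $\gamma$ has a finite limit, then $f^p\circ\gamma$ is good. If $\gamma$ tends to $\infty$, then $(f^p|_V)^{-1}\circ\gamma$ is good. As $f^p|_V$ is conjugate to an irrational rotation, we obtain two good curves with different endpoints $\zeta$. Both points $h^{-1}(\zeta)$ are marked.

Suppose instead that $h$ is not an automorphism. The function $\operatorname{Re}\frac{\zeta+h}{\zeta-h}$ is the Poisson integral of a positive measure. This is not a point mass, since $h$ would then be an automorphism. So it suffices to show that each point $\xi$ of its support is marked. If $h$ extends analytically across $\xi$, then $h(\xi)=\zeta$, and the claim follows from the open mapping theorem and reflection. Otherwise it follows from the third fact above, since every tail of $\tilde\gamma$ has positive capacity.

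Now let $\Xi$ be the set of points at which $\phi_U$ has radial limit $\infty$. We show that each marked point $\xi$ lies in $\overline\Xi$. Let $\beta_n\subset U$ be a maximal lift under $G$ of $\gamma|_{[x_n,\infty)}$, starting at $\phi_U(z_n)$. If $\beta_n$ is defined only on a bounded interval, then it tends to $\infty$. Otherwise, any finite accumulation point of $\beta_n$ is mapped by $G$ to the limit of $\gamma$, and so lies in $\partial U\cap K(f)$, which is empty. Thus $\beta_n$ tends to $\infty$ in both cases, and $\phi_U^{-1}\circ\beta_n$ joins $z_n$ to a point $\xi_n\in\Xi$. On these curves $h\to\zeta$ uniformly as $n\to\infty$. By Koebe's lemma their diameters tend to $0$, so $\xi_n\to\xi$.

It follows that $\Xi$ contains two points. Let $\Gamma$ be the image under $\phi_U$ of the two corresponding radii, so that $\Gamma\cup\{\infty\}$ is a Jordan curve. The two sectors between the radii are mapped to different sides of $\Gamma$. In each sector $\phi_U$ has a finite radial limit, and this is a point of $J(f)$ on the corresponding side.
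\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{dich}}\label{sec5}

The construction of orbits in the next lemma follows the proof of \cite[Theorem 1.3]{Os}.

\begin{lemma}\label{horse}
Let $S\supset K(f)\cap J(f)$ be as in Lemma~\ref{gen}. If $S$ can be partitioned into two relatively closed sets $A_1,A_2$ that both meet $J(f)$, then $S$ has many singleton components.
\end{lemma}

\begin{proof}
Each $A_i$ is open in $S$, so $A_i\cap J(f)$ is infinite. We can therefore choose disjoint closed discs $H_1,H_2$, centred on $J(f)$ and omitting the exceptional point, such that $H_i\cap S\subset A_i$. Let $H_0$ be any closed disc centred on $J(f)$. By the blowing up property, there exists $M$ such that $f^M(H_i)\supset H_1\cup H_2$ for $i=0,1,2$. Put
\[ \Lambda=\{z\in H_0\cap J(f) : f^{Mn}(z)\in H_1\cup H_2\text{ for all }n\ge1\}. \]
Then $\Lambda\subset K(f)\cap J(f)$. Let $\pi:\Lambda\to\{1,2\}^{\N}$ record which disc contains $f^{Mn}(z)$. By compactness and the complete invariance of $J(f)$, the map $\pi$ is onto. By Lemma~\ref{gen}, $\{z\}$ is a component of $S$ whenever $\pi(z)$ is not eventually periodic.

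Let $L\ge2$ be a Lipschitz constant for $f^M$ on a disc containing the $H_i$. Give $\{1,2\}^{\N}$ the metric in which sequences that first differ in place $n$ are at distance $L^{-n}$. If $\pi(z)$ and $\pi(w)$ are two such sequences, then $|z-w|\ge L^{-n}\operatorname{dist}(H_1,H_2)$. Hence $\pi$ is Lipschitz.

Only countably many sequences are eventually periodic, so the others form a set of Hausdorff dimension $\log2/\log L$. The dimension of its preimage under $\pi$ is at least as large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is Lemma~\ref{horse} with $S=K(f)\cap J(f)$.

For the other parts, let $S$ be obtained from $K(f)$ by removing all isolated Fatou components. Each of these is open and closed in $K(f)$. So $S$ is closed in $K(f)$, and the components of $K(f)$ are the isolated Fatou components together with the components of $S$. Also $S$ is forward invariant, since a boundary point of $U$ with bounded orbit is mapped to such a point for the Fatou component containing $f(U)$.

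Suppose that $S$ is partitioned into two non-empty relatively closed sets. If one of them meets a Fatou component $U$, then it contains $U$, and hence the non-empty set $\partial U\cap K(f)$. So both sets meet $J(f)$. By Lemma~\ref{horse}, $S$ has many singleton components, and therefore so has $K(f)$.

Otherwise $S$ is a component of $K(f)$ containing $K(f)\cap J(f)$. This proves (b), and shows that its first case occurs exactly when $S$ is connected.

In that case, any other component $U$ of $K(f)$ is an isolated Fatou component. Since $S\cap J(f)$ is dense in $J(f)$, a set $\Gamma\subset U$ as in Lemma~\ref{sep} would disconnect $S$. So $U$ is eventually mapped into a wild Siegel disc. Finally, $U$ is unbounded, because $f$ maps bounded Fatou components onto bounded Fatou components. This proves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dich}]
In the first case of Theorem~\ref{main}(b), part (c) shows that $K(f)$ has at most countably many components and that none is a singleton. If $f$ has no wild Siegel disc, there is only one. In the second case, $K(f)$ has many singleton components, and in particular uncountably many. Both statements follow.
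\end{proof}

\end{document}
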